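\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Strong traces without genuine nonlinearity]{Strong traces for $2\times2$ hyperbolic systems without genuine nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

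\begin{document}

\begin{abstract}
We prove that, for every strictly hyperbolic $2\times2$ system, the normal entropy fluxes of a bounded finite entropy solution have strong traces on Lipschitz curves, both pointwise and in $L^1$. The solutions themselves all have strong traces if and only if neither characteristic speed is constant on an arc of a rarefaction curve of its own family. This removes genuine nonlinearity and uniform strict hyperbolicity from a theorem of Talamini. We also show that the uniform trace property assumed in the theory of $a$-contraction can fail for finite entropy solutions of genuinely nonlinear systems, and that the shifts of that theory can be constructed without it.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bu$ be a bounded weak solution of a strictly hyperbolic system of two conservation laws,
\begin{equation}\label{eq:system}
\partial_t\bu+\partial_x f(\bu)=0,\qquad \bu:(0,\infty)\times\R\to\U\subset\R^2 .
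\end{equation}
We ask when $\bu$ has one-sided limits, in a strong topology, along a Lipschitz curve. In the absence of $BV$ bounds, such limits give a meaning to nonlinear boundary conditions and to the Rankine--Hugoniot relations. They also enter the relative entropy approach to uniqueness \cite{LV11,CKV22}.

For scalar laws, Vasseur \cite{Vas01} obtained strong traces when the flux is nondegenerate. Kwon and Vasseur \cite{KV07} and Panov \cite{Pan07} showed that, for an arbitrary flux, the normal entropy fluxes still have strong traces. For systems, Golding \cite{Gol23} treated isentropic gas dynamics with $\gamma=3$. The first general result is due to Talamini \cite{Tal26}. He proves that finite entropy solutions have pointwise traces if both families are genuinely nonlinear, and $L^1$ traces if in addition $\sup\lambda_1<\inf\lambda_2$. His proof uses genuine nonlinearity twice: for the compactness of blow-ups, and for a half-space Liouville theorem related to the one in \cite{AMT25}.

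Here we prove the analogue of the theorems of \cite{KV07,Pan07} for all strictly hyperbolic $2\times2$ systems, and deduce the exact condition under which the solution itself has traces. We keep from \cite{Tal26} the general plan of studying one-sided entropies and their normal traces under blow-up. Compactness and dispersion are replaced by the fact that, on a line, two densities with disjoint supports cannot pass through each other.

\subsection{General setting}
Our standing assumptions are those of \cite{Tal26}, without any nonlinearity. The flux is $C^2$, and the eigenvalues of $Df$ satisfy $\lambda_1<\lambda_2$ at each state. The Riemann invariants $(w,z)$ form a smooth chart, through which we identify
\[
\U=[\underline w,\overline w]\times[\underline z,\overline z].
\]
A \emph{pair} is an entropy--entropy flux pair of class $C^2$, that is, a solution $(\eta,q)$ of
\begin{equation}\label{eq:pair}
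q_w=\lambda_1\eta_w,\qquad q_z=\lambda_2\eta_z .
\end{equation}
It is called \emph{smooth} if $\eta\in C^\infty$. The system is genuinely nonlinear (GNL) if $\partial_w\lambda_1$ and $\partial_z\lambda_2$ never vanish.

\begin{defi}
A weak solution of \eqref{eq:system} is a \emph{finite entropy solution} if $\mu_\eta:=\partial_t\eta(\bu)+\partial_xq(\bu)$ is a locally finite measure for every pair. It is an \emph{entropy solution} if $\mu_\eta\le0$ whenever $\eta$ is convex.
\end{defi}

If there is a uniformly convex entropy, every entropy is a difference of two convex ones, so entropy solutions are finite entropy solutions.

\begin{defi}\label{def:traces}
Let $\gamma:[0,T]\to\R$ be Lipschitz. A measurable $\bu^+:(0,T)\to\U$ is a right trace of $\bu$ on $\gamma$
\begin{itemize}
\item in the \emph{pointwise} sense if, for a.e.\ $\bar t$,
\[
\lim_{r\to0}\frac1{r^2}\iint_{B_r(\bar t,\gamma(\bar t))\cap\{x>\gamma(t)\}}|\bu(t,x)-\bu^+(\bar t)|\dif x\dif t=0;
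\]
\item in the $L^1$ sense if $\displaystyle\lim_{r\to0}\esssup_{0<y<r}\int_0^T|\bu(t,\gamma(t)+y)-\bu^+(t)|\dif t=0$;
\item in the \emph{uniform} sense if $\displaystyle\lim_{r\to0}\int_0^T\esssup_{0<y<r}|\bu(t,\gamma(t)+y)-\bu^+(t)|\dif t=0$.
\end{itemize}
Left traces $\bu^-$ are defined in the same way.
\end{defi}

\begin{defi}
For $\bv\in\U$ and $\sigma\in\R$, the \emph{contact segment} $D(\bv,\sigma)$ consists of $\bv$ and of the states joined to $\bv$ by a segment $\{z=\mathrm{const}\}$ on which $\lambda_1\equiv\sigma$, or by a segment $\{w=\mathrm{const}\}$ on which $\lambda_2\equiv\sigma$. The system is \emph{weakly nonlinear} if every contact segment is a single point.
\end{defi}

By strict hyperbolicity, $D(\bv,\sigma)$ is a point or a closed segment. By \eqref{eq:pair}, every normal flux $q-\sigma\eta$ is constant on it. Our first result characterizes the systems whose solutions have traces.

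\begin{thm}\label{thm:iff}
For a strictly hyperbolic system \eqref{eq:system}, the following are equivalent.
\begin{itemize}
\item[(a)] The system is weakly nonlinear.
\item[(b)] Every finite entropy solution has pointwise traces on every Lipschitz curve.
\item[(c)] Every finite entropy solution has $L^1$ traces on every Lipschitz curve.
\end{itemize}
If there is a uniformly convex entropy, the same equivalence holds for entropy solutions.
\end{thm}

The implication from (a) to (c) is new even for GNL systems, since the ranges of $\lambda_1$ and $\lambda_2$ may overlap. Theorem \ref{thm:iff} follows from the next statement, which holds for every strictly hyperbolic system. It involves only one side of the curve, so it also applies at the boundary of a domain.

\begin{thm}\label{thm:main}
Let $\gamma:[0,T]\to\R$ be Lipschitz and let $S=\{0<t<T,\ 0<x-\gamma(t)<d\}$. Let $\bu:S\to\U$ be measurable, and suppose that $\mu_\eta$ is a finite measure on $S$ for every pair. Then there is a measurable $\bu^+:(0,T)\to\U$ such that, for a.e.\ $\bar t$,
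\begin{equation}\label{eq:main}
\lim_{r\to0}\ \esssup_{0<y<r}\ \frac1r\int_{\bar t-r}^{\bar t+r}\dist\Big(\bu(t,\gamma(t)+y),\,D\big(\bu^+(\bar t),\dot\gamma(\bar t)\big)\Big)\dif t=0 .
\end{equation}
Moreover, for every pair,
\begin{equation}\label{eq:mainL1}
\lim_{r\to0}\ \esssup_{0<y<r}\int_0^T\big|(q-\dot\gamma\eta)(\bu(t,\gamma(t)+y))-(q-\dot\gamma\eta)(\bu^+(t))\big|\dif t=0 .
\end{equation}
\end{thm}

The existence of uniform traces is the ``Strong Trace Property'' of Leger and Vasseur \cite{LV11}. It is a hypothesis of the weak--$BV$ uniqueness theorem of Chen, Krupa and Vasseur \cite{CKV22}, and one would like to add it to the list in Theorem \ref{thm:iff}. For finite entropy solutions this is impossible.

\begin{thm}\label{thm:counter}
There are a GNL system with $\sup\lambda_1<\inf\lambda_2$ and a finite entropy solution of it which has no uniform right trace on the line $\{x=0\}$.
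\end{thm}

Uniform traces are used in \cite{CKV22} to construct the shifts of the $a$-contraction method. Krupa \cite{Kru26} has shown that they cannot simply be dropped when a single entropy is controlled, his example being a system that is not GNL. He notes that it is unknown whether the traces of \cite{Gol23,Tal26} suffice for the method. For scalar convex laws, the corresponding difficulty was overcome in \cite{CLM21}. We show that, for finite entropy solutions of GNL systems, shifts exist without uniform traces.

Fix two pairs $(\eta_L,q_L)$, $(\eta_R,q_R)$ and a compact interval $I$. Let $\mathcal S$ be the class of finite entropy solutions with $\mu_{\eta_L}\le0$ and $\mu_{\eta_R}\le0$. A \emph{shift} for $\bu\in\mathcal S$ from $(t_0,x_0)$, $t_0\ge0$, is a Lipschitz curve $h:[t_0,\infty)\to\R$ with $h(t_0)=x_0$ such that, for a.e.\ $t$,
\begin{equation}\label{eq:shift}
\dot h\in I,\qquad (q_R-\dot h\,\eta_R)(\bu^+)\le(q_L-\dot h\,\eta_L)(\bu^-).
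\end{equation}
Here $\bu^\pm$ are the $L^1$ traces on $h$. A solution is \emph{elementary} if it is constant on each side of a line $\{x=\sigma t\}$.

\begin{thm}\label{thm:shift}
Let $f$ be smooth and GNL. If every elementary solution in $\mathcal S$ has a shift from the origin, then every $\bu\in\mathcal S$ has a shift from every point.
\end{thm}

Inserting Theorems \ref{thm:iff} and \ref{thm:shift} into the argument of \cite{CKV22} gives the following.

\begin{coro}\label{cor:CKV}
Let $f$ be smooth and satisfy \cite[Assumption 1.1]{CKV22} on an open set containing $\U$, with strictly convex entropy $E$. Then the weak--$BV$ stability theorem \cite[Theorem 1.3]{CKV22} holds, with no trace hypothesis, for $\U$-valued finite entropy solutions that satisfy the entropy inequality for $E$ up to $t=0$. In particular, such a solution coincides with any sufficiently small $BV$ entropy solution that has the same initial datum.
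\end{coro}

Two questions are left open. The example in Theorem \ref{thm:counter} is not an entropy solution, and we do not decide whether entropy solutions of GNL systems have uniform traces. We also do not treat states, such as the vacuum, where strict hyperbolicity is lost.

\subsection{Structure of the paper}
Section \ref{sec:entropies} constructs the entropies that we use. Section \ref{sec:normal} shows that, at almost every point of a curve, the weak normal traces of all pairs are those of a single state. Section \ref{sec:lagr} contains a transport estimate. In Section \ref{sec:half} we combine it with a stopping-time argument to obtain a half-space stability theorem. Theorems \ref{thm:iff} and \ref{thm:main} are deduced in Section \ref{sec:proofs}. Sections \ref{sec:counter} and \ref{sec:shifts} contain the counterexample and the construction of shifts.

\section{Preliminaries on entropies}\label{sec:entropies}

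Eliminating $q$ from \eqref{eq:pair} gives
\begin{equation}\label{eq:goursat}
\eta_{wz}=a\,\eta_w+b\,\eta_z,\qquad a=\frac{\partial_z\lambda_1}{\lambda_2-\lambda_1},\quad b=\frac{\partial_w\lambda_2}{\lambda_1-\lambda_2}.
\end{equation}
The coefficients are smooth, because the inverse chart satisfies $\bu_{wz}=a\bu_w+b\bu_z$. The \emph{cross} through $\bv=(w_0,z_0)$ is the set $\{w=w_0\}\cup\{z=z_0\}$. We use the classical theory of the Goursat problem \cite[Section 9.3]{Ser00}. Given smooth $A(w)$ and $B(z)$ with $A(w_0)=B(z_0)$, there is a smooth solution of \eqref{eq:goursat} with $\eta(\cdot,z_0)=A$ and $\eta(w_0,\cdot)=B$. It is unique in every subrectangle containing $\bv$, and $\|\eta\|_{C^2}\le C(\|A\|_{C^2}+\|B\|_{C^2})$.

\begin{lemma}\label{lem:sup}
Let $P=(\eta,q)\in C^1$ solve $q_w=\lambda_1\eta_w$, $q_z=\lambda_2\eta_z+g$, and let $K$ be the cross through $\bv$. Then
\[
\max_\U|P|\le C\Big(\max_K|P|+\max_w\int|g(w,z)|\dif z\Big).
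\]
\end{lemma}

\begin{proof}
Put $R_i=q-\lambda_i\eta$. Then $|P|\le C(|R_1|+|R_2|)$, and
\[
\partial_wR_1=-\eta\,\partial_w\lambda_1,\qquad \partial_zR_2=g-\eta\,\partial_z\lambda_2 .
\]
Let $N=\max e^{-k(|w-w_0|+|z-z_0|)}|P|$. Integrating the two equations from $K$ bounds $N$ by the right-hand side of the statement plus $CN/k$. Choose $k$ large.
\end{proof}

One-sided entropies are classical \cite{Ser00,PT00}. To make them positive on the whole of their support we use an exponential weight, as in Lax \cite{Lax71}.

\begin{lemma}\label{lem:onesided}
\begin{itemize}
\item[(i)] For $\xi\in(\underline w,\overline w)$ there are smooth pairs $P^\pm_\xi=(\eta,q)$ which vanish on $\{\pm(w-\xi)\le0\}$ and satisfy $\eta>0$ and $|q|\le C\eta$ elsewhere. The same holds with $z$ in place of $w$.
\item[(ii)] A smooth pair vanishing at $\bv=(w_0,z_0)$ is the uniform limit, as $\eps\to0$, of sums of four smooth pairs which vanish respectively on
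\[
\{w\le w_0+\eps\},\quad\{w\ge w_0-\eps\},\quad\{z\le z_0+\eps\},\quad\{z\ge z_0-\eps\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) By symmetry we construct only $P^+_\xi$. On the cross through $(\xi,\underline z)$ prescribe $B=0$, $A(w)=0$ for $w\le\xi$, and $A(w)=\exp(kw-\frac1{w-\xi})$ for $w>\xi$. By uniqueness $\eta=0$ for $w\le\xi$, and we take $q=0$ there. Set $N(w)=\int_\xi^w\max_z|\eta_w(s,z)|\dif s$. Read \eqref{eq:goursat} first as a linear ODE for $\eta_z$ and then as one for $\eta_w$. This gives, with $C$ independent of $k$,
\[
|\eta_z|\le CN,\qquad \Big|\eta_w-A'(w)\exp\int_{\underline z}^za(w,s)\dif s\Big|\le CN .
\]
Hence $N'\le CA'+CN$, and Gronwall's lemma gives $N\le CA\le CA'/k$. For large $k$ it follows that $\eta_w>0$ on $\{w>\xi\}$. The claim now follows from $\eta=\int_\xi^w\eta_w$ and $q=\int_\xi^w\lambda_1\eta_w$.

(ii) Let $A,B$ be the data of the pair on the cross through $\bv$. Multiply $A'$ and $B'$ by smooth cutoffs that vanish within distance $\eps$ of $w_0$ and $z_0$ and equal $1$ beyond distance $2\eps$. Integrate from $w_0$ and $z_0$. The resulting data split into four parts, one on each arm of the cross. By uniqueness, the four corresponding pairs, normalized by $q(\bv)=0$, vanish on the required sets. Their sum differs from the given pair by $O(\eps)$ on the cross, and hence on $\U$ by Lemma \ref{lem:sup}.
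\end{proof}

\begin{lemma}\label{lem:cut}
Fix $\bv=(w_0,z_0)$. There is a smooth pair $P^0=(\eta^0,q^0)$ with $\eta^0\ge1$ on $\U$ and $q^0=\lambda_2\eta^0$ on $\{z=z_0\}$. For every $\eps\in(0,1)$ there are a smooth pair $P^\eps=(\eta^\eps,q^\eps)$ and a function $\theta_\eps(z)\in[0,1]$ such that
\begin{equation}\label{eq:cut}
P^\eps(\bv)=0,\qquad |P^\eps-\theta_\eps P^0|\le C\eps,\qquad \eta^\eps\ge\mathbf 1_{\{|z-z_0|\ge\eps\}}-C\eps ,
\end{equation}
with $C$ independent of $\eps$.
\end{lemma}

\begin{proof}
Every pair satisfies $(q-\lambda_2\eta)_w=(\lambda_1-\lambda_2)(\eta_w-b\eta)$. Take the data $A(w)=\exp\int_{w_0}^wb(s,z_0)\dif s$ and $B=1$, with $q(\bv)=\lambda_2(\bv)$. Then $q=\lambda_2\eta$ on $\{z=z_0\}$, and $\eta>0$ on some strip $\{|z-z_0|\le2\delta\}$. Add large multiples of the pairs of Lemma \ref{lem:onesided}(i) supported in $\{z\ge z_0+\delta\}$ and $\{z\le z_0-\delta\}$, whenever these levels are interior. After multiplication by a constant we obtain $P^0$.

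Let $\theta_\eps$ be smooth, equal to $0$ near $z_0$ and to $1$ for $|z-z_0|\ge\eps$, and monotone on each side of $z_0$. Let $P^\eps$ be the pair with $\eta^\eps=\theta_\eps\eta^0$ on the cross through $\bv$ and $q^\eps(\bv)=0$. The difference $P^\eps-\theta_\eps P^0$ solves the system of Lemma \ref{lem:sup} with $g=-\theta_\eps'(q^0-\lambda_2\eta^0)$. Since $|q^0-\lambda_2\eta^0|\le C|z-z_0|$, we have $\int|g|\dif z\le C\eps$. On the cross, the first component of the difference vanishes and the second is therefore $O(\eps)$. Lemma \ref{lem:sup} gives \eqref{eq:cut}.
\end{proof}

\begin{lemma}\label{lem:nu}
In the setting of Theorem \ref{thm:main} there is a finite measure $\nu$ on $S$ such that $|\mu_\eta|\le C_\eta\nu$ for every smooth pair.
\end{lemma}

\begin{proof}
The closed graph theorem gives $|\mu_\eta|(S)\le C\|\eta\|_{C^2}$. Extend the Goursat data of a smooth entropy, on a fixed cross, to smooth functions of a fixed period, and expand them in Fourier series. This yields $\eta=c_0+\sum_{k\ge1}c_k\eta_k$, where the entropies $\eta_k$ do not depend on $\eta$, $\|\eta_k\|_{C^2}\le Ck^2$, and $|c_k|\le C_\eta k^{-4}$. Take $\nu=\sum_kk^{-4}|\mu_{\eta_k}|$.
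\end{proof}

\section{Weak normal traces}\label{sec:normal}

By a \emph{field} we mean a bounded vector field $X=(\rho,m)$, on an open subset of the $(t,y)$ plane, whose divergence $\partial_t\rho+\partial_ym$ is a locally finite measure. A level $y_0$ is \emph{regular} for a bounded function $F$ if it is a Lebesgue point of $y\mapsto F(\cdot,y)\in L^1_{loc}$. Regular times are defined likewise. Almost all levels and times are regular, and on the corresponding lines the mollifications of $F$ converge in $L^1_{loc}$.

Let $y_0$ be regular for a field $X$, let $J$ be a compact interval, and let $g:J\to(0,\infty)$ be Lipschitz. Then
\begin{multline}\label{eq:balance}
\Big|\int_J\int_0^1m(t,y_0+sg(t))\dif s\dif t-\int_Jm(t,y_0)\dif t\Big|\\
\le\|\rho\|_\infty\Big(\int_J|\dot g|\dif t+2\max_Jg\Big)+|\dv X|\big(J\times[y_0,y_0+\max_Jg]\big).
\end{multline}
For smooth fields, this is the divergence theorem on $\{t\in J,\ y_0<y<y_0+sg(t)\}$, averaged over $s$. The general case follows by mollification.

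Write $S_\delta=(0,T)\times(0,\delta)$. We recall the following facts \cite{Anz83,CF99}. If $X$ is a field on $S_d$ with finite divergence, then $m(\cdot,y)$ has a weak$^*$ limit $\tr X\in L^\infty(0,T)$ as $y\to0$ along regular levels. If $X$ is extended by zero to $y<0$, its divergence gains the term $\tr X\dif t$ on $\{y=0\}$.

The next proposition is the main new ingredient. For continuity equations without sources, a trace renormalization theorem of this kind was proved by Dovetta, Marconi and Spinolo \cite{DMS21}. We need to allow arbitrary measures as sources. The proof averages the proportion of the first density over a fixed amount of mass, rather than over a fixed length.

\begin{prop}\label{prop:exclusion}
Let $X_i=(\rho_i,m_i)$, $i=1,2$, be fields on $S_d$ with finite divergence, such that
\[
\rho_i\ge0,\qquad|m_i|\le M\rho_i,\qquad\rho_1\rho_2=0 .
\]
Then $\tr X_1\cdot\tr X_2=0$ a.e.\ in $(0,T)$.
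\end{prop}

\begin{proof}
Put $X=(\rho,m)=X_1+X_2$ and $\Delta=m_1\rho_2-m_2\rho_1$. Fix $\delta<d/3$ and $h>0$. Choose a smooth $\zeta(y)\in[0,1]$ with $\zeta=1$ on $[0,\delta]$, $\zeta=0$ on $[2\delta,\infty)$, and $|\zeta'|\le2/\delta$. Omitting the variable $t$, define
\[
E(y,y')=\exp\Big(-\frac1h\int_y^{y'}\rho\Big),\qquad
\vartheta(y)=\frac1h\int_y^{2\delta}\zeta(y')\rho_1(y')E(y,y')\dif y' .
\]
Then $0\le\vartheta\le1$ and
\begin{equation}\label{eq:theta}
h\,\partial_y\vartheta=\rho\vartheta-\zeta\rho_1 .
\end{equation}

\textbf{1.} Suppose first that the fields are smooth up to $y=0$, and drop the assumption $\rho_1\rho_2=0$. Set $G=h\,\partial_t\vartheta+m\vartheta-\zeta m_1$. From \eqref{eq:theta},
\begin{equation}\label{eq:transport}
h\,X_1\cdot\nabla\vartheta=\rho_1G+\vartheta\Delta,\qquad h\,X_2\cdot\nabla\vartheta=\rho_2G+(\zeta-\vartheta)\Delta .
\end{equation}
Consequently
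\[
\partial_yG=\dv(\vartheta X-\zeta X_1)=\frac\rho hG+s-\zeta'm_1,\qquad s:=\vartheta\dv X-\zeta\dv X_1+\frac{\zeta\Delta}h .
\]
Since $G(2\delta)=0$, we get $G(y)=-\int_y^{2\delta}E(y,y')(s-\zeta'm_1)(y')\dif y'$. We have $\partial_yE=\rho(y)E/h$ and $\partial_{y'}E=-\rho(y')E/h$, so Fubini's theorem and $|m_1|\le M\rho$ give
\[
\int_0^\delta\frac\rho h|G|\dif y\le\int_0^{2\delta}|s|\dif y'+\int_\delta^{2\delta}|\zeta'm_1|\,E(\delta,y')\dif y'\le\int_0^{2\delta}|s|\dif y'+\frac{2Mh}\delta .
\]
Together with \eqref{eq:transport}, this bounds $\dv(\vartheta X_2)$ and $\dv((1-\vartheta)X_1)$ in $L^1(0,\delta)$ at each time. Let $\varphi\in C^1_c(0,T)$ with $|\varphi|\le1$, and let $\psi=\varphi(t)(1-y/\delta)$. Integration by parts gives
\begin{multline}\label{eq:tested}
\Big|\int_0^T\varphi\,(\vartheta m_2)(t,0)\dif t+\iint_{S_\delta}\vartheta X_2\cdot\nabla\psi\Big|\\
\le C\iint_{\operatorname{supp}\varphi\times(0,2\delta)}\Big(|\dv X_1|+|\dv X_2|+\frac{|\Delta|}h\Big)+\frac{2MTh}\delta ,
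\end{multline}
where $C$ is an absolute constant. The same bound holds for $(1-\vartheta)X_1$.

\textbf{2.} Now mollify the given fields with a kernel that averages over larger values of $y$. The conditions $\rho_i\ge0$ and $|m_i|\le M\rho_i$ are preserved. Keep $h$ fixed and remove the mollification. Then $\Delta\to0$ in $L^1$, because $\Delta=0$ for the given fields. The functions $\vartheta$ converge in $L^1$, and so do their boundary values $\vartheta(\cdot,0)$, which are given by integrals in $y$. Finally, $m_i(\cdot,0)\to\tr X_i$ weakly$^*$. Thus \eqref{eq:tested} holds for the given fields, with $\tr X_2$ in place of $m_2(\cdot,0)$ and with right-hand side
\[
C\big(|\dv X_1|+|\dv X_2|\big)(S_{3\delta})+2MTh/\delta .
\]

\textbf{3.} Let $h\to0$ along a sequence for which $\vartheta\to\vartheta_0$ and $\vartheta(\cdot,0)\to\beta\in[0,1]$ weakly$^*$. By \eqref{eq:theta}, $\rho\vartheta_0=\rho_1$ in $S_\delta$. Since $\rho_1\rho_2=0$, this gives $\vartheta_0X_2=0$ and $(1-\vartheta_0)X_1=0$ there. The double integral on the left of \eqref{eq:tested} therefore tends to zero. Taking the supremum over $\varphi$, we obtain
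\[
\int_0^T\big(\beta\,|\tr X_2|+(1-\beta)|\tr X_1|\big)\dif t\le2C\big(|\dv X_1|+|\dv X_2|\big)(S_{3\delta}).
\]
The integrand is at least $\min_i|\tr X_i|$, and the right-hand side tends to zero with $\delta$.
\end{proof}

We return to Theorem \ref{thm:main} and pass to the coordinates $(t,y)=(t,x-\gamma(t))$. Each pair $P=(\eta,q)$ defines a field
\[
X^P=\big(\eta(\bu),\,q(\bu)-\dot\gamma\,\eta(\bu)\big)
\]
on $S_d$, whose divergence is $\mu_\eta$ written in the new coordinates.

\begin{prop}\label{prop:state}
There is a measurable $\bu^+:(0,T)\to\U$ such that $\tr X^P=(q-\dot\gamma\eta)(\bu^+)$ a.e., for every smooth pair $P=(\eta,q)$.
\end{prop}

\begin{proof}
\textbf{1.} Let $\alpha_t$ be a Young measure generated by $\bu(\cdot,y)$ along a sequence of regular levels tending to zero. Then $\Lambda_t(P):=\langle\alpha_t,q-\dot\gamma(t)\eta\rangle$ is a representative of $\tr X^P(t)$. It is linear in $P$ and continuous for the uniform norm.

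Let $\underline w<\xi''<\xi<\xi'<\overline w$. Let $P'$ and $P''$ be smooth pairs vanishing on $\{w\le\xi'\}$ and $\{w\ge\xi''\}$ respectively. For all large integers $j,k$, the fields of $P'+jP_\xi^+$ and $P''+kP^-_\xi$ satisfy the assumptions of Proposition \ref{prop:exclusion}. Thus, for a.e.\ $t$, the polynomial $\Lambda_t(P'+jP^+_\xi)\,\Lambda_t(P''+kP^-_\xi)$ vanishes for all large $j,k$. Its constant term must vanish:
\begin{equation}\label{eq:product}
\Lambda_t(P')\,\Lambda_t(P'')=0 .
\end{equation}
Using rational levels and countable uniformly dense sets of pairs, we find one null set of times outside which \eqref{eq:product} holds for all $\xi''<\xi'$ and all such $P',P''$.

\textbf{2.} For these times, let $w^+(t)$ be the infimum of the $\xi\in[\underline w,\overline w]$ such that $\Lambda_t$ annihilates every smooth pair vanishing on $\{w\le\xi\}$. This function is measurable, since countably many conditions determine it. Every $\xi>w^+(t)$ has the stated property. If $\xi<w^+(t)$, then \eqref{eq:product} shows that $\Lambda_t$ annihilates every smooth pair vanishing on $\{w\ge\xi\}$. Define $z^+(t)$ in the same way, and put $\bu^+=(w^+,z^+)$.

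By Lemma \ref{lem:onesided}(ii), $\Lambda_t$ annihilates every smooth pair vanishing at $\bu^+(t)$. Apply this to $P-P(\bu^+(t))$.
\end{proof}

\section{A Lagrangian estimate}\label{sec:lagr}

A divergence-free field in the plane is tangent to the level sets of a Lipschitz Hamiltonian. This is the basis of the one-dimensional theory in \cite{Gus16} and of the Lagrangian representation in \cite{Tal26}. We need a version with error terms. In the following lemma, $Y$ describes a marked portion of the mass carried by $X$. If enough mass has entered through a given level, then the marked mass found just above that level must have entered with it.

\begin{lemma}\label{lem:transport}
Let $L=t_1-t_0>0$ and $Q=[t_0,t_1]\times[y_0-2ML,y_0+2ML]$. Let $X=(\rho,m)$ and $Y=(\tilde\rho,\tilde m)$ be fields near $Q$, for which $y_0$ and $t_1$ are regular. Suppose that
\[
1\le\rho\le M,\qquad|m|\le M,\qquad|Y-\theta X|\le\eps\le1
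\]
for some measurable $\theta$ with values in $[0,1]$. If $r>0$ and $\int_{t_0}^{t_1}m(t,y_0)\dif t>Mr$, then
\[
\int_{y_0}^{y_0+r}\tilde\rho(t_1,y)\dif y\le\int_{t_0}^{t_1}\tilde m(t,y_0)\dif t+C\eps L+C\big(|\dv X|+|\dv Y|\big)(Q),
\]
where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
Take $y_0=0$. The determinant $\Delta=\rho\tilde m-m\tilde\rho$ satisfies $|\Delta|\le2M\eps$. Mollify both fields and keep the notation. The bounds on $\rho$ and $m$, the inequality $\tilde\rho\ge-\eps$, and the strict flux inequality persist. The determinant now satisfies $\iint_Q(|\Delta|-2M\eps)_+=o(1)$, where $o(1)$ refers to the mollification parameter. Set
\[
H(t,y)=\int_0^y\rho(t,y')\dif y'-\int_{t_0}^tm(t',0)\dif t' ,
\]
so that $H_y=\rho$ and $H_t=-m+\int_0^y\dv X\dif y'$. Define $\tilde H$ from $Y$ in the same way. We have to bound $\tilde H(t_1,r)$ from above.

For $0<c<ML$, the level set $\{H=c\}$ is a graph $y=\Gamma_c(t)$ contained in $Q$. We have $0\le\Gamma_c(t_0)\le c$, so $\tilde H(t_0,\Gamma_c(t_0))\le Cc$. The flux assumption gives $H(t_1,r)<0$, so $\Gamma_c(t_1)>r$. Hence $\tilde H(t_1,r)\le\tilde H(t_1,\Gamma_c(t_1))+2ML\eps$. Along the graph,
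\[
\frac{\mathrm d}{\mathrm dt}\tilde H(t,\Gamma_c(t))=\tilde H_t-\frac{\tilde\rho}\rho H_t\le\frac{|\Delta|}\rho+C\int_{-2ML}^{2ML}\big(|\dv X|+|\dv Y|\big)\dif y .
\]
Integrate in $t$ and average over $c\in(0,c_0)$. The set $\{0<H<c_0\}$ has area at most $c_0L$, so the term containing $\Delta$ contributes
\[
\frac1{c_0}\iint_{\{0<H<c_0\}}|\Delta|\dif y\dif t\le2M\eps L+\frac{o(1)}{c_0}.
\]
Remove the mollification, and then let $c_0\to0$.
\end{proof}

\section{Half-space stability theorem}\label{sec:half}

This section replaces the Liouville theorem of \cite{Tal26}. We work with the blow-up sequence itself, which need not be compact, and we control it on individual lines.

\begin{thm}\label{thm:stability}
Let $R_n\to\infty$, and let $\bu_n:(-R_n,R_n)^2\to\U$ be measurable and equal to a fixed state $\bv$ for $y<0$. Let $\sigma_n(t)$ be uniformly bounded and converge in $L^1_{loc}$ to a constant $\sigma$. Suppose that, for every smooth pair $P=(\eta,q)$,
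\[
X^P_n=\big(\eta(\bu_n),\,q(\bu_n)-\sigma_n\eta(\bu_n)\big)
\]
is a field and $|\dv X_n^P|(K)\to0$ for all compact $K$. If $y_n\in(0,1)$ is a regular level for $\bu_n$, then
\[
\lim_{n\to\infty}\int_{-1}^1\dist\big(\bu_n(t,y_n),D(\bv,\sigma)\big)\dif t=0 .
\]
\end{thm}

We first outline the proof. At least one family is transversal to the boundary at the state $\bv$. Lemma \ref{lem:transport} then fixes the corresponding Riemann invariant, and what remains is a scalar problem. This gives convergence in the plane. On a single line, however, the transversal flux might change sign at small scales. We therefore stop at the first scale at which it has dropped by one half, in the manner of Calder\'on and Zygmund. The same argument applies at that scale, and shows that stopping is rare.

\begin{proof}
\textbf{1.} \emph{Notation.} Either $\lambda_2(\bv)>\sigma$ or $\lambda_1(\bv)<\sigma$. Reversing time and replacing $f$ by $-f$ exchanges the two cases, so we assume the first. Write $\bv=(w_0,z_0)$. Then $D=D(\bv,\sigma)$ lies on the line $\Sigma=\{z=z_0\}$.

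Let $X_n=(\rho_n,m_n)$ and $Y_n=(\tilde\rho_n,\tilde m_n)$ be the fields of the pairs $P^0$ and $P^\eps$ of Lemma \ref{lem:cut}. For small $\eps$ they satisfy the pointwise assumptions of Lemma \ref{lem:transport}, with a fixed $M$ and with $C\eps$ in place of $\eps$. Put
\[
m_*=(q^0-\sigma\eta^0)(\bv)=(\lambda_2(\bv)-\sigma)\eta^0(\bv)>0,\qquad \nu_n=|\dv X_n|+|\dv Y_n| .
\]

Call a smooth pair \emph{signed} if it vanishes at $\bv$ and if, for some $c>0$ and one choice of sign,
\begin{equation}\label{eq:signed}
0\le c\,\eta\le\pm(q-\sigma\eta)\qquad\text{on }\Sigma .
\end{equation}
For every $(w,z_0)\notin D$ there is a signed pair with $\eta(w,z_0)=1$. Indeed, there is an interval strictly between $w_0$ and $w$ on which $\lambda_1(\cdot,z_0)-\sigma$ has one sign and is bounded away from zero. Let $\eta(\cdot,z_0)$ pass monotonically from $0$ to $1$ across this interval and be constant on either side. Then \eqref{eq:signed} follows from $(q-\sigma\eta)_w=(\lambda_1-\sigma)\eta_w$.

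\textbf{2.} \emph{Convergence in the plane.} On the level $y=-1$ we have $\tilde m_n=0$ and $m_n\to m_*$ in $L^1_{loc}$. Given $R>0$, apply Lemma \ref{lem:transport} there with $r=R$ and $L=2MR/m_*$. For large $n$, and uniformly for a.e.\ $|t|<R$, we get
\[
\int_{-1}^{R-1}\eta^\eps(\bu_n(t,y))\dif y\le C_R\,\eps+o(1).
\]
Since $\eps$ is arbitrary, \eqref{eq:cut} shows that $\dist(\bu_n,\Sigma)\to0$ in $L^1_{loc}$.

Let $P$ be a signed pair, and let $(\bar\rho,\bar m)$ be a weak$^*$ limit point of $X^P_n$. This field is bounded and divergence free in $\R^2$, vanishes for $y<0$, and satisfies $0\le c\bar\rho\le\pm\bar m$. Testing with $\varphi=e^{-|t|-ky}$ gives $kc\iint\bar\rho\varphi\le\iint\bar\rho\varphi$. Taking $k>1/c$, we find $\bar\rho=0$. The negative part of $\eta(\bu_n)$ tends to zero, so $\eta(\bu_n)\to0$ in $L^1_{loc}$. As this holds for all signed pairs, $\dist(\bu_n,D)\to0$ in $L^1_{loc}$.

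It follows that $(q-\sigma_n\eta)(\bu_n)\to(q-\sigma\eta)(\bv)$ in $L^1_{loc}$ for every smooth pair. Use \eqref{eq:balance} with a constant $g$, let $n\to\infty$, and then let $g\to0$. We obtain
\begin{equation}\label{eq:weakslice}
\sup_{J}\Big|\int_J\big[(q-\sigma_n\eta)(\bu_n(t,y_n))-(q-\sigma\eta)(\bv)\big]\dif t\Big|\longrightarrow0 ,
\end{equation}
where $J$ ranges over the subintervals of $[-3,3]$.

\textbf{3.} \emph{The stopping scale.} Call a nondegenerate compact interval $J\subset[-3,3]$ \emph{bad} if
\[
\int_Jm_n(t,y_n)\dif t\le\tfrac12m_*|J| .
\]
By \eqref{eq:weakslice}, the supremum of the lengths of the bad intervals tends to zero. Since $y_n$ is regular, there is $r_n\in(0,1/n)$ such that
\begin{equation}\label{eq:floor}
\int_{-2}^2\int_0^1|\bu_n(t,y_n+sr)-\bu_n(t,y_n)|\dif s\dif t\le\frac1n\qquad\text{for all }r\in(0,r_n].
\end{equation}
Define
\[
\ell_n(t)=\max\Big\{r_n,\ \sup_{J\text{ bad}}\big(2|J|-\dist(t,J)\big)\Big\}.
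\]
This function is positive and $1$-Lipschitz, and it tends to zero uniformly. Define $\tau_n(t)<t$ by $\int_{\tau_n(t)}^t\ell_n^{-1}=1$. Along the flow of $-\ell_n$, the function $\log\ell_n$ changes at rate at most $1$. Therefore
\[
(1-e^{-1})\,\ell_n(t)\le t-\tau_n(t)\le(e-1)\,\ell_n(t).
\]
A bad interval containing $t$ has length at most $\ell_n(t)/2$. Hence $[\tau_n(t),t]$ is not bad, and for $|t|\le2$ and large $n$,
\begin{equation}\label{eq:good}
\int_{\tau_n(t)}^tm_n(t',y_n)\dif t'>\tfrac14m_*\ell_n(t).
\end{equation}

\textbf{4.} \emph{The solution at the stopping scale.} Fix $0<\kappa\le\min\{1,m_*/(4M)\}$. Let $\alpha_n^\kappa$ be the law of $\bu_n(t,y_n+s\kappa\ell_n(t))$ when $(t,s)$ is uniformly distributed in $(-2,2)\times(0,1)$. We claim that
\begin{equation}\label{eq:omega}
\omega(\kappa):=\limsup_{n\to\infty}\,\langle\alpha_n^\kappa,\dist(\cdot,D)\rangle\longrightarrow0\qquad\text{as }\kappa\to0 .
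\end{equation}
By \eqref{eq:good} and Lemma \ref{lem:transport}, for large $n$ and a.e.\ $|t|<2$,
\[
\int_{y_n}^{y_n+\kappa\ell_n(t)}\tilde\rho_n(t,y)\dif y\le\int_{\tau_n(t)}^t\tilde m_n(t',y_n)\dif t'+C\eps\ell_n(t)+C\nu_n\big([\tau_n(t),t]\times[-1,2]\big).
\]
Divide by $\ell_n(t)$ and integrate over $(-2,2)$. By Fubini's theorem, each time $t'$ receives the weight
\[
W(t')=\int_{-2}^2\mathbf 1_{\{\tau_n(t)\le t'\le t\}}\frac{\mathrm dt}{\ell_n(t)} .
\]
The definition of $\tau_n$ gives $0\le W\le1$, with $W=1$ on $[-2,\tau_n(2)]$ and $W=0$ outside $[\tau_n(-2),2]$. Thus
\[
4\kappa\,\langle\alpha_n^\kappa,\eta^\eps\rangle\le\int_{-2}^2\tilde m_n(t,y_n)\dif t+C\|\ell_n\|_\infty+C\eps+C\nu_n\big([-3,3]\times[-1,2]\big).
\]
By \eqref{eq:weakslice} and $P^\eps(\bv)=0$, the right-hand side tends to $C\eps$. Since $\eps$ is arbitrary, \eqref{eq:cut} shows that every limit point $\alpha^\kappa$ of $(\alpha^\kappa_n)_n$ is concentrated on $\Sigma$.

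Next apply \eqref{eq:balance} to the field of a signed pair, with $J=[-2,2]$ and $g=\kappa\ell_n$. Together with \eqref{eq:weakslice} and \eqref{eq:signed}, this gives
\[
0\le c\,\langle\alpha^\kappa,\eta\rangle\le|\langle\alpha^\kappa,q-\sigma\eta\rangle|\le C_\eta\kappa .
\]
Hence every limit point of such measures $\alpha^\kappa$, as $\kappa\to0$, is concentrated on $D$. This proves \eqref{eq:omega}.

\textbf{5.} \emph{Stopping is rare.} Let $B_n=\{t\in[-1,1]:\ell_n(t)>r_n\}$. For $t\in B_n$, the supremum defining $\ell_n(t)$ is attained, by compactness, at a bad interval $J$. Then $t\in5J$, and for $t'\in J$ we have
\[
\ell_n(t')\le\ell_n(t)+\dist(t,J)+|J|=3|J| .
\]
Apply Vitali's covering lemma to the intervals $5J$. It gives disjoint bad intervals $J_i$, contained in $[-2,2]$ for large $n$, with $\ell_n\le3|J_i|$ on $J_i$ and $|B_n|\le25\sum_i|J_i|$. By the definition of a bad interval and \eqref{eq:balance},
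\begin{multline*}
\tfrac12m_*|J_i|\le\int_{J_i}\big(m_*-m_n(t,y_n)\big)\dif t\\
\le\int_{J_i}\int_0^1\big|m_*-m_n(t,y_n+s\kappa\ell_n(t))\big|\dif s\dif t+7M\kappa|J_i|+|\dv X_n|(J_i\times[0,2]).
\end{multline*}
Now $|m_n-m_*|\le C\dist(\bu_n,D)+C|\sigma_n-\sigma|$. Summing over $i$ gives $\limsup_n|B_n|\le C(\omega(\kappa)+\kappa)$. The set $B_n$ does not depend on $\kappa$, so $|B_n|\to0$.

On $[-1,1]\setminus B_n$ we have $\ell_n=r_n$. Therefore \eqref{eq:floor} gives
\[
\int_{-1}^1\dist(\bu_n(t,y_n),D)\dif t\le C|B_n|+\frac1n+4\langle\alpha_n^\kappa,\dist(\cdot,D)\rangle .
\]
Let $n\to\infty$ and then $\kappa\to0$.
\end{proof}

\section{Pointwise traces and \texorpdfstring{$L^1$}{L1} traces}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work in the coordinates $(t,y)$, with $\nu$ from Lemma \ref{lem:nu} and $\bu^+$ from Proposition \ref{prop:state}.

\textbf{1.} Project the restriction of $\nu$ to $S_\delta$ onto the time axis, and let $g_\delta$ be the a.e.\ derivative of the resulting measure. The functions $g_\delta$ decrease as $\delta\downarrow0$, and $\int g_\delta\le\nu(S_\delta)\to0$. It follows that, for a.e.\ $\bar t$,
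\begin{equation}\label{eq:density}
\nu\big((\bar t-r,\bar t+r)\times(0,r)\big)=o(r).
\end{equation}
Fix such a $\bar t$ which is also a Lebesgue point of $\dot\gamma$ and of $\bu^+$. Extend $\bu$ to $y<0$ by the constant $\bv=\bu^+(\bar t)$. For every smooth pair, $X^P$ is divergence free in $\{y<0\}$. By Proposition \ref{prop:state}, its divergence on $\{y=0\}$ is bounded by $C|\bu^+(t)-\bv|\dif t$. In view of \eqref{eq:density}, for every sequence $\delta_n\to0$ the functions
\[
\bu_n(t,y)=\bu(\bar t+\delta_nt,\delta_ny),\qquad\sigma_n(t)=\dot\gamma(\bar t+\delta_nt)
\]
satisfy the assumptions of Theorem \ref{thm:stability}. Its conclusion holds for every choice of regular levels $y_n\in(0,1)$, and this proves \eqref{eq:main}.

\textbf{2.} Let $F(\bu,\sigma)$ be locally Lipschitz, and suppose that $F(\cdot,\sigma)$ is constant on each $D(\bv,\sigma)$. Put
\[
e_y(t)=\big|F(\bu(t,y),\dot\gamma(t))-F(\bu^+(t),\dot\gamma(t))\big|
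\]
for $t\in(0,T)$, and $e_y(t)=0$ otherwise. By Step 1, for a.e.\ $\bar t$ we have $\frac1{2y}\int_{\bar t-y}^{\bar t+y}e_y\dif t\to0$ as $y\to0$ along regular levels. The integral of this average over $\bar t\in\R$ equals $\int_0^Te_y\dif t$. By dominated convergence,
\begin{equation}\label{eq:F}
\int_0^Te_y\dif t\longrightarrow0 .
\end{equation}
The choice $F=q-\sigma\eta$ gives \eqref{eq:mainL1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
Assume (a), and apply Theorem \ref{thm:main} on time intervals bounded away from $t=0$. Since $\bu$ is bounded, the omitted times contribute arbitrarily little. Every contact segment is a point, so integrating \eqref{eq:main} in $y$ gives the pointwise trace. We may also take $F(\bu,\sigma)=\bu$ in \eqref{eq:F}, which gives the $L^1$ trace. Left traces follow by the reflection $x\mapsto-x$.

If (a) fails, let $\bv_0\ne\bv_1$ lie on a contact segment of speed $\sigma$. Put $\bu=\bv_1$ where $4^{-k}<x-\sigma t<2\cdot4^{-k}$ for some integer $k\ge1$, and $\bu=\bv_0$ elsewhere. For every pair, $(q-\sigma\eta)(\bu)$ is constant, so $\mu_\eta=0$. Thus $\bu$ is a weak solution, and it is both an entropy solution and a finite entropy solution. It has neither a pointwise nor an $L^1$ right trace on $\{x=\sigma t\}$.
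\end{proof}

\begin{remark}
For smooth $f$, the state space in Theorem \ref{thm:main} need not be a rectangle. Suppose that it is a compact set, near which there is a chart of Riemann invariants. Extend $\lambda_1$ and $\log(\lambda_2-\lambda_1)$ smoothly to a rectangle. The pairs of the extended speeds restrict to pairs of the system, and the proof uses nothing else. Weak nonlinearity near the state space then gives pointwise and $L^1$ traces. This covers isentropic gas dynamics away from vacuum, for every smooth pressure law with $p'>0$ which is not an affine function of the specific volume on any interval.
\end{remark}

\section{Failure of uniform traces}\label{sec:counter}

A jump of size $s$ produces entropy at rate $O(s^3)$. A peak of height one built from $N$ steps therefore costs only $O(N^{-2})$. We arrange for such peaks to be present at most times.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
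Consider $w_t+(w^2/2)_x=0$, $z_t+(z^2/2)_x=0$ on $\U=[0,2]\times[3,4]$, and take $z\equiv3$. The entropies have the form $A(w)+B(z)$, so it suffices to construct a solution $w$ of Burgers' equation.

\textbf{1.} \emph{A local modification of a shock.} Put $p_c=cx-c^2t/2$. If $p$ is obtained from such functions and constants by finitely many maxima and minima, then $p_t+p_x^2/2=0$ a.e., so $p_x$ is a weak solution. The potential $\min\{p_1,1\}$ gives the shock from $1$ to $0$ along $x=1+t/2$. For $\delta\in(0,1)$, replace it by
\[
\min\big\{p_1,\,1,\,\max\{p_{1-\delta},p_2\}\big\}.
\]
This changes the solution only in a bounded quadrilateral, with time range $0<t<\frac2{1-\delta}$. From left to right, the states are
\begin{align*}
&1,\ 1-\delta,\ 2,\ 1,\ 0&&\text{for }0<t<1,\\
&1,\ 1-\delta,\ 2,\ 0&&\text{for }1<t<\tfrac1{1-\delta},\\
&1,\ 1-\delta,\ 0&&\text{for }\tfrac1{1-\delta}<t<\tfrac2{1-\delta}.
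\end{align*}
We \emph{mark} the jump from $2$ to $1$ in the first phase, and the jump from $1-\delta$ to $0$ in the last.

Say that a jump from $a$ down to $a-s$ has type $(a,s)$. By Galilean invariance and scaling, we can make the same modification on any short piece of such a jump. The new marked jump has type $(a+s,s)$ for a fraction $(1-\delta)/2$ of the time; we call this a promotion. It has type $(a-\delta s,(1-\delta)s)$ for a fraction $1/2$ of the time. At each time the number of jumps grows by at most three, and the new jumps have size at most $2s$.

\textbf{2.} \emph{Iteration.} Fix $N\ge2$ and put $\delta=N^{-2}$. Start from the weak solution equal to $1/N$ on the strip
\[
\Big\{\frac1{2N+1}<x-\frac t{2N}<\frac1{2N}\Big\}
\]
and to $0$ elsewhere. Mark the right edge of the strip for $0<t<1$. We perform $N$ rounds of the following operation. From each marked segment, discard a fraction $\delta/2$ at either end. Cut the rest into pieces so short that the corresponding quadrilaterals meet no other jump. Modify each piece as in Step 1, and keep only the new marks. At most one jump is marked at any time.

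Call the result $w_N$. It takes values in $[0,2]$. At a.e.\ time it has at most $3N+2$ jumps, each of size at most $2/N$. Its entropy production therefore has total variation at most $C_\eta N^{-2}$ per unit time. By taking short enough pieces, we ensure that the $w_N$ have disjoint supports, contained in $\{0<x<2/N\}$ for $t<1$ and separated by nonempty gaps. Hence $w=\sum_Nw_N$ is a finite entropy solution with values in $[0,2]$.

\textbf{3.} \emph{The peaks.} Choose $t$ uniformly in $(0,1)$. With probability at least $1-2/N$, it still carries a mark after $N$ rounds. Conditionally on this event, the promotions are independent and have probability $(1-\delta)/(2-\delta)$. So, with probability tending to one, there are at least $N/3$ of them. The size of the marked jump never falls below $(1-1/N)/N$, and a round without promotion lowers its left state by at most $N^{-3}$. Thus, for large $N$, $\esssup_xw_N(t,x)\ge1/4$ on a set of times whose measure tends to one.

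It follows that, for a.e.\ $t\in(0,1)$ and every $r>0$, the function $w(t,\cdot)$ has essential supremum at least $1/4$ and essential infimum $0$ on $(0,r)$. No uniform trace exists.
\end{proof}

\section{Shifts without uniform traces}\label{sec:shifts}

We use two known results. The first is a consequence of the Liouville theorem of Ancona, Marconi and Talamini \cite{AMT25}. For a finite entropy solution of a smooth GNL system, there is a Radon measure $\nu$ such that the solution has vanishing mean oscillation at every point outside
\[
\mathbf J=\Big\{p:\limsup_{r\to0}\nu(B_r(p))/r>0\Big\}.
\]
By the usual density estimate, $\mathbf J$ is $\sigma$-finite for $\mathscr H^1$. The second is the Besicovitch projection theorem \cite[Theorem 18.1]{Mat95}: a purely unrectifiable planar Borel set of finite, and hence also one of $\sigma$-finite, $\mathscr H^1$ measure has null projection in almost every direction. It allows us to proceed without knowing whether $\mathbf J$ is rectifiable.

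\begin{proof}[Proof of Theorem \ref{thm:shift}]
By concatenation, it suffices to construct the shift on a bounded interval $[t_0,T]$. For a Lipschitz curve $h$ with slopes in $I$, put
\[
Z^h=(\eta_L,q_L)(\bu)\,\mathbf 1_{\{x<h(t)\}}+(\eta_R,q_R)(\bu)\,\mathbf 1_{\{x>h(t)\}} .
\]
Off the graph of $h$, the measure $\dv Z^h$ is nonpositive. On the graph, by Theorem \ref{thm:iff}, it equals
\[
\big[(q_R-\dot h\eta_R)(\bu^+)-(q_L-\dot h\eta_L)(\bu^-)\big]\dif t .
\]
Thus \eqref{eq:shift} is equivalent to $\dv Z^h\le0$. Moreover, for every such curve,
\begin{equation}\label{eq:upper}
\dv Z^h\le C\,\delta_{\{x=h(t)\}}\dif t .
\end{equation}

\textbf{1.} Call a point \emph{good} if some sequence of blow-ups of $\bu$ at that point converges in $L^1_{loc}$ to an elementary solution. The limit then belongs to $\mathcal S$. All points outside $\mathbf J$ are good.

Split $\mathbf J$ into a subset of countably many $C^1$ arcs and a purely unrectifiable set. On the arcs, the points with tangent parallel to the $x$ axis occupy a null set of times, by Sard's lemma. The remaining points of the arcs lie on countably many Lipschitz graphs over the $t$ axis. By Theorem \ref{thm:iff}, they are good outside a null set of times. By the projection theorem, there is $\beta$ with $|\beta s|\le1/2$ for all $s\in I$ such that $t+\beta x$ maps the unrectifiable part to a null set.

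Given $\eps\in(0,1/2)$, we can therefore choose an open set $V\subset\R$, with $t_0\in V$ and $|V|\le\eps$, such that all points with $t>0$ outside
\[
O=\{t\in V\}\cup\{t+\beta x\in V\}
\]
are good. Along any curve with slopes in $I$, the function $t+\beta x$ increases at rate at least $1/2$. Such a curve therefore spends a time at most $3\eps$ in $O$.

\textbf{2.} We claim that from each point $p=(t_1,x_1)$ with $t_0\le t_1<T$ there starts an arc $h$, defined on some interval $[t_1,t_1+r]\subset[t_0,T]$ with $r>0$ and with slopes in $I$, which either stays in $O$ or satisfies
\begin{equation}\label{eq:step}
\int_{\{t_1<t<t_1+r\}}\varphi\dif(\dv Z^h)\le C\eps r\|\varphi\|_{C^1}\qquad\text{for all }0\le\varphi\in C^1_c .
\end{equation}
This is clear if $p\in O$. Otherwise $\bu(p+r_n\,\cdot)\to\bu_\infty$ for some $r_n\to0$ and some elementary $\bu_\infty\in\mathcal S$. Let $g$ be a shift for $\bu_\infty$ from the origin, and take $h(t)=x_1+r_ng((t-t_1)/r_n)$. On $(0,1)\times\R$, the rescaled fields $Z_n=Z^h(p+r_n\,\cdot)$ converge in $L^1_{loc}$ to a field $Z_\infty$ with $\dv Z_\infty\le0$.

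Choose $\psi\in C_c^\infty((0,1)\times\R)$, with values in $[0,1]$, equal to $1$ on the graph of $g$ over $[\eps,1-\eps]$. Split the rescaled test function using $1=(1-\psi)+\psi$. Use \eqref{eq:upper} on the first part and integrate by parts in the second. The left-hand side of \eqref{eq:step} with $r=r_n$, divided by $r_n$, is then at most
\[
C\eps\|\varphi\|_\infty-\varphi(p)\iint Z_n\cdot\nabla\psi+C_\psi r_n\|\nabla\varphi\|_\infty .
\]
Since $-\iint Z_n\cdot\nabla\psi\to\langle\dv Z_\infty,\psi\rangle\le0$, the claim follows for a large $n$ independent of $\varphi$.

\textbf{3.} Starting from $(t_0,x_0)$, concatenate these arcs by transfinite recursion, using the Lipschitz bound to continue at limit times. Each arc has positive duration, so we reach $T$ after countably many arcs. We obtain a curve $h_\eps$ with slopes in $I$. The open time intervals of its arcs cover $(t_0,T)$ up to a countable set. By \eqref{eq:upper}, \eqref{eq:step} and Step 1,
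\[
\langle\dv Z^{h_\eps},\varphi\rangle\le C(1+T)\,\eps\,\|\varphi\|_{C^1}\qquad\text{for all }0\le\varphi\in C^1_c((t_0,T)\times\R).
\]
Along a sequence $\eps\to0$, the curves $h_\eps$ converge uniformly to a curve $h$ with slopes in $I$. Then $Z^{h_\eps}\to Z^h$ in $L^1_{loc}$, and so $\dv Z^h\le0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CKV}]
We run the proof of \cite[Theorem 1.3]{CKV22}, which uses the trace hypothesis for two purposes.

The first is to evaluate boundary terms when the entropy inequality is integrated between Lipschitz curves. This occurs in the estimate for rarefactions and in the summation over fronts \cite[Sections 4 and 7]{CKV22}. Only $L^1$ traces are needed for it, and Theorem \ref{thm:iff} provides them.

The second is the existence of shifts, stated in \cite[Section 4]{CKV22} and proved in \cite{GKV23}. Let $(\bu_L,\bu_R)$ be a small shock and let $a_L,a_R>0$ be admissible weights. Write $E(\bu|\bv)=E(\bu)-E(\bv)-\nabla E(\bv)\cdot(\bu-\bv)$, and take
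\[
\eta_L=a_LE(\cdot|\bu_L),\qquad\eta_R=a_RE(\cdot|\bu_R),
\]
with the corresponding relative fluxes. The cited result says that every solution with uniform traces that satisfies the entropy inequality for $E$ has a shift in the sense of \eqref{eq:shift} from every point, with a fixed interval $I$ of speeds for each family. Here $\mu_{\eta_L}$ and $\mu_{\eta_R}$ are positive multiples of $\mu_E$. The elementary solutions in $\mathcal S$ have uniform traces, so the cited result applies to them. Theorem \ref{thm:shift} extends it, with the same weights and the same intervals, to all of $\mathcal S$. The modified front tracking scheme, the construction of the weights, and the passage to the limit in \cite{CKV22} are unchanged.
\end{proof}

\begin{thebibliography}{AMT25}

\bibitem[AMT25]{AMT25} F. Ancona, E. Marconi, L. Talamini, \emph{Liouville type theorem and kinetic formulation for $2\times2$ systems of conservation laws}, arXiv:2502.12840.

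\bibitem[Anz83]{Anz83} G. Anzellotti, \emph{Pairings between measures and bounded functions and compensated compactness}, Ann. Mat. Pura Appl. 135 (1983).

\bibitem[CF99]{CF99} G.-Q. Chen, H. Frid, \emph{Divergence-measure fields and hyperbolic conservation laws}, Arch. Ration. Mech. Anal. 147 (1999).

\bibitem[CKV22]{CKV22} G. Chen, S. G. Krupa, A. F. Vasseur, \emph{Uniqueness and weak-BV stability for $2\times2$ conservation laws}, Arch. Ration. Mech. Anal. 246 (2022). Numbering as in arXiv:2010.04761.

\bibitem[CLM21]{CLM21} A. A. Contreras Hip, X. Lamy, E. Marconi, \emph{Generalized characteristics for finite entropy solutions of Burgers' equation}, arXiv:2109.08683.

\bibitem[DMS21]{DMS21} S. Dovetta, E. Marconi, L. V. Spinolo, \emph{Initial-boundary value problems for merely bounded nearly incompressible vector fields in one space dimension}, arXiv:2105.11157.

\bibitem[Gol23]{Gol23} W. Golding, \emph{Unconditional regularity and trace results for the isentropic Euler equations with $\gamma=3$}, SIAM J. Math. Anal. 55 (2023).

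\bibitem[GKV23]{GKV23} W. Golding, S. G. Krupa, A. F. Vasseur, \emph{Sharp $a$-contraction estimates for small extremal shocks}, J. Hyperbolic Differ. Equ. 20 (2023).

\bibitem[Gus16]{Gus16} N. A. Gusev, \emph{On the one-dimensional continuity equation with a nearly incompressible vector field}, arXiv:1610.08848.

\bibitem[Kru26]{Kru26} S. G. Krupa, \emph{The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture}, arXiv:2609.09353.

\bibitem[KV07]{KV07} Y.-S. Kwon, A. Vasseur, \emph{Strong traces for solutions to scalar conservation laws with general flux}, Arch. Ration. Mech. Anal. 185 (2007).

\bibitem[Lax71]{Lax71} P. D. Lax, \emph{Shock waves and entropy}, in Contributions to Nonlinear Functional Analysis, Academic Press, 1971.

\bibitem[LV11]{LV11} N. Leger, A. Vasseur, \emph{Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations}, Arch. Ration. Mech. Anal. 201 (2011).

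\bibitem[Mat95]{Mat95} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[Pan07]{Pan07} E. Yu. Panov, \emph{Existence of strong traces for quasi-solutions of multidimensional conservation laws}, J. Hyperbolic Differ. Equ. 4 (2007).

\bibitem[PT00]{PT00} B. Perthame, A. E. Tzavaras, \emph{Kinetic formulation for systems of two conservation laws and elastodynamics}, Arch. Ration. Mech. Anal. 155 (2000).

\bibitem[Ser00]{Ser00} D. Serre, \emph{Systems of Conservation Laws 2}, Cambridge University Press, 2000.

\bibitem[Tal26]{Tal26} L. Talamini, \emph{Strong traces for solutions of $2\times2$ nonlinear hyperbolic systems}, arXiv:2606.23497.

\bibitem[Vas01]{Vas01} A. Vasseur, \emph{Strong traces for solutions of multidimensional scalar conservation laws}, Arch. Ration. Mech. Anal. 160 (2001).

\end{thebibliography}

\end{document}
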